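\documentclass[12pt,a4paper]{article}
\usepackage{amscd,amsmath,amssymb}

\newcommand{\IA}{{\mathbb A}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\IZ}{{\mathbb Z}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\an}{{\rm an}}
\newcommand{\et}{{\text{\rm\'et}}}
\newcommand{\Nis}{{\rm Nis}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\RG}{R\Gamma}
\newcommand{\uHom}{\underline{\rm Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\colim}{\operatorname{colim}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\eps}{\varepsilon}
\newcommand{\isom}{\overset{\cong}{\longrightarrow}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\ }
\newcommand{\sect}[1]{\bigskip\begin{center}{\bf #1}\end{center}}

\begin{document}

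\begin{center}
{\bf\large A non-archimedean GAGA theorem for zero-cycles, with
applications to the cohomological Hasse principle}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
Zero-cycles on a variety over a local field are usually studied by means
of a model over the valuation ring. The Bertini theorems of Jannsen and
Saito [JS] serve this purpose. They are used in the finiteness theorem of
Saito and Sato [SS] and in the restriction isomorphism of Kerz, Esnault and
Wittenberg [KEW], which compute relative zero-cycles on the special fibre,
for coefficients prime to the residue characteristic $p$. Analogues for
higher Chow groups and for $p$-torsion coefficients are conjectured in
[KEW, \S10]; see [Lu1], [Lu2], [HL] for partial results. These statements
presuppose a discrete valuation and a regular model, and regular models are
not known to exist in general.

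We prove a theorem of this kind in which no model occurs. Let $X$ be a
smooth projective variety of dimension $d$ over any complete
non-archimedean field of characteristic $0$. Let $X^\an$ be the topological
space of Berkovich, and let $\pi$ be the projection to it from the analytic
\'etale site. Then for all $n\geq 1$, all $i$ and all $j\geq d$,
$$
H^i(X,\IZ/n(j))\isom H^i(X^\an,\tau_{\leq j}R\pi_*\mu_n^{\otimes j}),
$$
with motivic cohomology on the left (Theorem 4 and Corollary 2). Thus
$CH_0(X)/n$, $SK_1(X)/n$ and all higher Chow groups of zero-cycles with
finite coefficients are assembled from the Galois cohomology of complete
valued fields. The integer $n$ may be divisible by $p$.

The main application is a Hasse principle in every dimension. If $K$ is the
function field of $X$ and $j\geq d$, then a class in
$H^{j+1}(K,\mu_n^{\otimes j})$ vanishes as soon as it vanishes in all
completions of $K$ (Theorem 5). Harbater, Hartmann and Krashen [HHK] proved
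a principle of this type for curves over a discretely valued field, with $n$
prime to $p$. For local fields and $j=d+1$ such principles go back to Kato
[Ka], cf.\ [KS]. In both of our theorems the bound $j\geq d$ is sharp for
every $d$. We do not prove the finiteness of $CH_0(X)/p$ over $p$-adic
fields predicted by Colliot-Th\'el\`ene [CT]; Corollary 2 only turns it
into a question about one sheaf on a compact space.

Several ingredients have precedents. Section 1 follows the idea, due to
Voevodsky, of splitting Mayer--Vietoris sequences on the affine line by
finite correspondences; Ayoub [Ay] did this in rigid geometry for
presheaves invariant under the unit ball. Our presheaves are not invariant
under the unit ball if $p$ divides $n$. Section 2 adapts the argument by
which Suslin and Voevodsky [SV] computed singular homology. The use of power
maps in Section 3 was suggested by the proof of the cancellation theorem
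[V2]. Patching on Berkovich curves was developed by Mehmeti [Me], and an Oka
principle for \'etale Chow groups over $\mathbb C$ is studied in [Ao].

Throughout, $k$ is a field of characteristic $0$ which is complete for a
non-trivial non-archimedean absolute value. A {\it complete extension}
$L/k$ is a complete valued field whose absolute value extends that of $k$.
We fix $n\geq1$ and put $\Lambda=\IZ/n$ and $\eps=|n|^2/2$. Then $\eps<1$,
and the binomial series for $(1+x)^{1/n}$ converges for $|x|<\eps$.

\sect{0. Motives as sheaves on Berkovich spaces}

Let $DM$ be the category of effective motivic complexes over $k$ with
coefficients in $\Lambda$. Its objects are the (unbounded) complexes $N$ of
Nisnevich sheaves of $\Lambda$-modules with transfers whose cohomology
sheaves $\cH^i(N)$ lie in the category $HI$ of homotopy invariant sheaves.
We work in the usual $\infty$-categorical enhancement, so that cones and
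colimits are functorial. We write $\RG(X,N)$ for Nisnevich hypercohomology
and extend it by continuity to limits of smooth varieties. For a field $L$
we write $N(L)=\RG(\Spec L,N)$. The following results will be used.

\begin{itemize}
\item[(A)] ([MVW], [V1], [V2]) The motives $M(X)$ of smooth varieties
generate $DM$ under shifts and colimits. The tensor product is right
$t$-exact, and extension of the base field is $t$-exact and monoidal.
Cancellation holds, as do the projective bundle and blow-up formulas. For
$F\in HI$ and non-empty open $U\subset\IA^1$ one has $F(U)\subset F(k(t))$
and $H^i(U,F)=0$ for $i>0$.
\item[(B)] (Duality [V1, 4.3.7], together with cancellation) If $V$ is
smooth of pure dimension $e$ and $M\in DM$, the canonical map
$$
M\otimes\uHom(M(V),\Lambda(e))\longrightarrow\uHom(M(V),M(e))
$$
is an isomorphism.
\item[(C)] (Rigidity [SV, 4.4], [HY]) If $F\in HI$ and $A$ is the
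henselization of a smooth variety over a field $L\supset k$ at an
$L$-rational point, then $F(A)=F(L)$.
\item[(D)] ([SV, 3.1]) Let $V$ be a smooth affine curve over $L$ with smooth
compactification $C$, and let $\alpha\in F(V)$ with $F\in HI$. Then the
evaluation $z\mapsto\alpha(z)\in F(L)$ on zero-cycles factors through the
relative Picard group $\Pic(C,C\setminus V)$.
\item[(E)] ([V3]) If $\lambda$ is the projection from the \'etale to the
Nisnevich site, then $\Lambda(j)=\tau_{\leq j}R\lambda_*\mu_n^{\otimes j}$.
\end{itemize}

Let $X$ be a smooth $k$-variety. The space $X^\an$ is locally compact,
countable at infinity, and of cohomological dimension at most $\dim X$
[Be2, 1.2.18]. So unbounded complexes cause no problems of convergence. We
denote the completed residue field of $\xi\in X^\an$ by $H_\xi$.

A {\it chart} over a subset $S\subset X^\an$ is an \'etale morphism
$V\to X$ together with an analytic section $\sigma$ of $V^\an\to X^\an$ over
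an open neighbourhood of $S$. The charts over $S$ form a cofiltered system.
For a presheaf $P$ on \'etale $X$-schemes let $P^\an$ be the sheaf on
$X^\an$ associated with
$$
\Omega\longmapsto\underset{(V,\sigma)\ \text{over}\ \Omega}{\colim}\ P(V).
$$
By [Be2, 3.4.1], a chart over a point $\xi$ amounts to a factorization of
$\Spec H_\xi\to X$ through $V$. Hence the stalk of $P^\an$ at $\xi$ is
$P(\cO_\xi)$, where $\cO_\xi$ is the henselian local ring, ind-\'etale over
$X$, whose residue field $\kappa_\xi$ is the algebraic closure in $H_\xi$ of
the residue field of the point of $X$ below $\xi$. In particular
$P\mapsto P^\an$ is the inverse image for a morphism of topoi
$X^\an\to X_\Nis$, natural in $X$. For a complex $N$ we obtain the {\it
comparison map}
$$
\RG(X,N)\longrightarrow\RG(X^\an,N^\an).
$$
We also put $N\{S\}=\colim\RG(V,N)$, the colimit over the charts over $S$.

\head{Theorem 0} {\it For $N\in DM$ and $\xi\in X^\an$, the map
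$N^\an_\xi\to N(H_\xi)$ is a quasi-isomorphism.}

\head{Proof} (Compare [RO].) We may assume $N=F\in HI$. Write
$\kappa=\kappa_\xi$ and $H=H_\xi$. The ring $\cO_\xi$ is a filtered colimit
of henselian local rings of smooth varieties. Each of these has a
coefficient field, so (C) gives $F(\cO_\xi)=F(\kappa)$.

The field $H$ is a filtered colimit of smooth $\kappa$-algebras. Let $Y$ be
smooth over $\kappa$. Then $Y(\kappa)$ is dense in $Y(H)$, as one sees in
\'etale coordinates, because $\kappa$ is dense and algebraically closed in
$H$. A class in $F(\kappa)$ which dies in $F(H)$ dies on some $Y$ with an
$H$-point, hence with a $\kappa$-point. So $F(\kappa)\to F(H)$ is injective.
For $\alpha\in F(Y)$ the function $y\mapsto\alpha(y)$ on $Y(H)$ is locally
constant, by (C) and the implicit function theorem. So all its values come
from $F(\kappa)$, which proves surjectivity. $\square$

\head{Remarks 0} (i) Let $Z$ be a smooth closed subvariety of $X$, or the
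fibre of a smooth morphism $X\to S$ over $\Spec H_\xi$ for some
$\xi\in S^\an$. Then $Z^\an$ is a subspace of $X^\an$ with the same
completed residue fields. By Theorem 0, the restriction of $N^\an$ to
$Z^\an$ is the complex $N^\an$ formed on $Z$.

(ii) Let $F\in HI$ and $\alpha\in F^\an(\Omega)$. For a complete extension
$L/k$ and a point $x\in X(L)$ lying over $\Omega$ we have a value
$\alpha(x)\in F(L)$. By Theorem 0, $\alpha$ is determined by its values.
Using transfers we define $\alpha(z)\in F(L)$ for zero-cycles $z$ on $X_L$
supported over $\Omega$.

(iii) If $f:Y\to X$ is finite and $P$ is a Nisnevich sheaf, then
$(f_*P)^\an=f^\an_*P^\an$. Indeed $Y\times_X\Spec\cO_\xi$ is the disjoint
union of the $\Spec\cO_\zeta$ for the points $\zeta$ over $\xi$. If $f$ is a
finite morphism of smooth curves, the transfer therefore induces
$f_*:F^\an(f^{-1}\Omega)\to F^\an(\Omega)$, and
$(f_*\alpha)(x)=\alpha(f^*x)$.

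\sect{1. Reciprocity and acyclicity on the affine line}

Let $F\in HI$, and let $t$ be the coordinate of $\IA^1$. For non-zero
rational functions $g,h$ we write $g\approx h$ on a subset of $\IP^{1,\an}$
if $|g/h-1|<\eps$ at all of its points. This relation is compatible with
products and quotients. Let $\supp g$ be the compact set of points where
$g\approx1$ fails. It contains the zeros and poles of $g$.

\head{Theorem 1} {\it
\begin{itemize}
\item[(a)] Let $\Omega\subset\IA^{1,\an}$ be open and
$\alpha\in F^\an(\Omega)$. Then $\alpha(\dv g)=0$ for all $g\in k(t)^\times$
with $\supp g\subset\Omega$.
\item[(b)] Every section of $F^\an$ over $\{|t|\leq R\}$ is constant on
$\{|t|\leq\eps R\}$.
\item[(c)] $H^i(S,F^\an)=0$ for $i>0$ and every compact
$S\subset\IA^{1,\an}$.
\end{itemize}}

If (a) holds for a given $\alpha$ and $\Omega$, we say that $\alpha$ {\it
satisfies reciprocity} on $\Omega$. We begin with three lemmas.

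\head{Lemma 1} {\it If $\alpha$ comes from a chart $(V,\sigma)$ over
$\Omega$, then it satisfies reciprocity on $\Omega$.}

\head{Proof} Let $C$ be the smooth compactification of $V$. The section
$\sigma$ is an open immersion, and $C^\an$ is covered by the open sets
$U_1=\sigma(\Omega)$ and $U_2=C^\an\setminus\sigma(\supp g)$. On
$U_1\cap U_2$ we have $g=h^n$ for an analytic unit $h$. Gluing by $h$ gives
a line bundle which is trivialized on $U_2\supset C\setminus V$. Its $n$-th
power is $\cO(\sigma_*\dv g)$ with its canonical trivialization. By coherent
GAGA, $\sigma_*\dv g$ is divisible by $n$ in $\Pic(C,C\setminus V)$. Now
apply (D). $\square$

\medskip
By a {\it disc} we mean a set $\{|P|\leq r\}$ with $P\in k[t]$ irreducible
and $r>0$. The space $\IA^{1,\an}$ is the quotient, by the Galois group, of
the affine line over the completed algebraic closure of $k$, and our discs
are the images of the usual closed discs there. The description of that line
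in [Be1, 4.2] therefore gives the following. Discs are compact, and two
discs are nested or disjoint. The sets $\{|P|<r'\}$ with $r'>r$ form a basis
of neighbourhoods of $\{|P|\leq r\}$. A disc properly contained in another
lies in its interior. The intersection of a chain of discs is a point or a
disc. Finally, every neighbourhood of the Gauss point of a disc $D$ contains
the complement in $D$ of finitely many smaller discs.

\head{Lemma 2} {\it Let $\cU$ be a family of open sets covering a disc $D$,
and consider a property of discs contained in $D$. Assume that a disc $D'$
has the property whenever it properly contains disjoint discs
$D_1,\dots,D_s$ $(s\geq0)$ which have the property and for which
$D'\setminus\bigcup D_i$ lies in one member of $\cU$. Then $D$ has the
property.}

\head{Proof} Otherwise choose a maximal chain of discs in $D$ without the
property, and let $Z$ be its intersection. Every disc properly contained in
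$Z$ has the property. There are $U\in\cU$ and finitely many disjoint discs
$D_i\subsetneq Z$ (none if $Z$ is a point) such that $Z$ is covered by $U$
and the interiors of the $D_i$. By compactness these open sets cover some
member $D'$ of the chain. Then $D'$ has the property, a contradiction.
$\square$

\medskip
For a non-constant $P\in k[t]$ and $0<r<r'$ consider the compact sets
$$
I=\{|P|\leq r\},\qquad O=\{|P|\geq r'\}\cup\{\infty\}.
$$
Choose $a\geq1$ and $c\in k$ with $r^a<|c|<r'^{\,a}$, and put
$u_m=(P^a/c)^m$. If a rational function $w$ has no pole on $I$, then
$wu_m\to0$ uniformly on $I$. If $w$ has no pole on $O\setminus\{\infty\}$,
then $w/u_m\to0$ uniformly on $O$.

\head{Lemma 3} {\it For $g\in k(t)^\times$ there is $g_1\in k(t)^\times$
with $g_1\approx g$ on $I$ and $g_1\approx1$ on $O$.}

\head{Proof} Write $g$ as a quotient of coprime polynomials. Let $B$ be the
factor of the denominator whose zeros lie in $O$, let $A$ be the factor of
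the numerator whose zeros lie in $I$, and put $v=B/(Au_m)$. For large $m$
the functions $v$ and $vg$ have absolute value $<\eps$ on $O$, and their
inverses have absolute value $<\eps$ on $I$. Take $g_1=(1+vg)/(1+v)$.
$\square$

\head{Proof of Theorem 1 (b)} A section $\alpha$ over $D=\{|t|\leq R\}$
extends to a neighbourhood. Let $\cU$ consist of the open sets on which
$\alpha$ comes from a chart. We apply Lemma 2 to the property that $\alpha$
satisfies reciprocity on some neighbourhood of the disc.

Let $D'$ and $D_i=\{|P_i|\leq r_i\}$ be as in that lemma, with
$D'\setminus\bigcup D_i\subset U\in\cU$. Choose disjoint sets
$\Omega_i=\{|P_i|<r_i'\}\subset D'$, with $r_i'>r_i$, on which reciprocity
holds. Then $\Omega'=U\cup\bigcup\Omega_i$ is a neighbourhood of $D'$. Let
$\supp g\subset\Omega'$. By Lemma 3 there are $g_i$ with
$\supp g_i\subset\Omega_i$ and $g_i\approx g$ on $D_i$. The function
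$g_0=g/\prod g_i$ has support in $\Omega'\setminus\bigcup D_i\subset U$.
Hence $\alpha(\dv g_0)=0$ by Lemma 1, and so $\alpha(\dv g)=0$.

Thus $\alpha$ satisfies reciprocity near $D$. For $|x|\leq\eps R$ the
function $(t-x)/t$ has support in $D$, so $\alpha(x)=\alpha(0)$. The same
holds over every complete extension of $k$, and (b) follows from Remark
0 (ii).

\head{Proof of Theorem 1 (a)} We may assume that $g$ is non-constant. The
finite morphism $\varphi=1/(1-g):\IP^1\to\IP^1$ satisfies
$\varphi^{-1}\{|t|\leq1/\eps\}=\supp g$ and
$\dv g=\varphi^*(1)-\varphi^*(0)$. So $\varphi_*\alpha$ is a section over
$\{|t|\leq1/\eps\}$, and (b) gives
$\alpha(\dv g)=(\varphi_*\alpha)(1)-(\varphi_*\alpha)(0)=0$.

\medskip
For (c) we need a substitute for the Laurent decomposition.

\head{Lemma 4} {\it Let $r<s<s'<r'$, and let $\alpha$ be a section of
$F^\an$ over $A=\{r<|P|<r'\}$. Let $A\subset\{|t|\leq R\}$. Then there are
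sections $\alpha_+$ over $S_+=\{|P|\leq s'\}$ and $\alpha_-$ over
$S_-=\{|P|\geq s,\ |t|\leq R\}$ such that $\alpha=\alpha_++\alpha_-$ on
$S_+\cap S_-$.}

\head{Proof} Put $u=u_m$. For a point $x$ with values in a complete
extension $L/k$ consider
$$
g_+=\frac{1+u\cdot(t-x)}{1+u},\qquad g_-=\frac{u+t-x}{u+1}.
$$
The function $|t-x|$ is bounded below for $t\in O$, $x\in S_+$, and for
$t\in I$, $x\in S_-$. Also $|x|$ is bounded on $S_+\cup S_-$. Hence for
large $m$, independent of $x$ and $L$, we have
$$
\begin{array}{lll}
x\in S_+: & g_+\approx1\ \text{ on } I, & g_+\approx t-x\ \text{ on } O,\\
x\in S_-: & g_-\approx t-x\ \text{ on } I, & g_-\approx1\ \text{ on } O,
\end{array}
$$
and in each case the zeros of the numerator and of the denominator lie over
$A$. The divisor of zeros of the numerator of $g_\pm$ is
$\varphi_\pm^*(x)$, for the finite morphisms $\varphi_+=t+1/u$ and
$\varphi_-=t+u$ from $\IP^1$ to itself. In particular
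$\varphi_\pm^{-1}(S_\pm)\subset A$. Let $z$ be the divisor of zeros of
$1+u$, and put $\alpha_\pm=(\varphi_\pm)_*\alpha-\alpha(z)$ on $S_\pm$. For
$x\in S_+\cap S_-$ the function $(t-x)/(g_+g_-)$ has support over $A$. Part
(a), applied over $L$, gives $\alpha(x)=\alpha_+(x)+\alpha_-(x)$. $\square$

\head{Proof of Theorem 1 (c)} The line has cohomological dimension $1$. So
only $H^1$ matters, and $H^1(D,F^\an)\to H^1(S,F^\an)$ is surjective for a
disc $D\supset S$. A torsor under $F^\an$ on $D$ extends to a neighbourhood.
Let $\cU$ consist of the open sets on which it is trivial, and apply Lemma 2
to the property of being trivial near the disc.

With $D'$, $D_i$ and $U$ as before, the torsor is trivial on $U$ and on
disjoint sets $\{|P_i|<r_i'\}\subset D'$. Let $\alpha_i$ be the transition
section on $\{r_i<|P_i|<r_i'\}$. Decompose it by Lemma 4, with
$r_i<s_i<s_i'<r_i'$ and with $R$ so large that $D\subset\{|t|<R\}$. Cover
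$D'$ by the open sets
$$
U_i=\{|P_i|<s_i'\},\qquad
U_0=(U\cap\{|t|<R\})\setminus\textstyle\bigcup_i\{|P_i|\leq s_i\}.
$$
The section $\alpha_{i,+}$ is defined on $U_i$, and $\alpha_{i,-}$ is
defined on all the other members of this covering. Therefore the cocycle
$(\alpha_i)$ is a coboundary, and the torsor is trivial near $D'$.
$\square$

\head{Corollary 1} {\it Let $N\in DM$. For compact $S\subset\IA^{1,\an}$ one
has $H^i(S,N^\an)=\cH^i(N)^\an(S)$. For every smooth variety $Y$,}
$$
\RG(Y^\an,N^\an)\isom\RG((Y\times\IA^1)^\an,N^\an).
$$

\head{Proof} The first claim follows from Theorem 1 (c). Let $p_R$ be the
proper projection from $\{|t|\leq R\}\subset(Y\times\IA^1)^\an$ to $Y^\an$.
The zero section gives a splitting $Rp_{R*}N^\an=N^\an\oplus E_R$. By
topological proper base change and Remark 0 (i), the stalks of
$Rp_{R*}N^\an$ are the cohomology complexes of discs over the fields
$H_\xi$. By Theorem 1, $E_R\to E_{\eps R}$ is therefore zero on cohomology
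sheaves. A composite of $\dim Y+1$ such maps is zero on hypercohomology.
Hence $R\lim_R\RG(Y^\an,E_R)=0$, which is the second claim. $\square$

\sect{2. Motives which vanish on complete fields}

Call $Q\in DM$ {\it negligible} if $Q(L)=0$ for all complete extensions
$L/k$. The functors $Q\mapsto Q(L)$ are $t$-exact and commute with colimits.
So negligible objects are stable under colimits, shifts and truncations.

\head{Theorem 2} {\it If $Q$ is negligible, then $Q\otimes M$ is negligible
for every $M\in DM$.}

\head{Proof} Let $Y$ be smooth and let $V\to Y$ be \'etale, where $V$ may be
an infinite disjoint union of varieties. Call $V$ a {\it covering} if
$V(L)\to Y(L)$ is surjective for all complete extensions $L/k$. For a
covering let $G$ be the complex of presheaves
$$
\cdots\longrightarrow\Lambda_{tr}(V\times_YV)\longrightarrow\Lambda_{tr}(V)
\longrightarrow\Lambda_{tr}(Y),
$$
with $\Lambda_{tr}(Y)$ in degree $0$, and let $C(V/Y)\in DM^{\leq0}$ be its
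motive.

\head{Claim 1} {\it $C(V/Y)\otimes M$ is negligible for every $M\in DM$.}

\medskip
We have $C(V/Y)\otimes M(X)=C(V\times X/Y\times X)$, and coverings are
stable under complete extension of $k$. So it suffices to show
$C(V/Y)(k)=0$.

First we check that $G^\an$ is acyclic on every smooth variety. By the proof
of [MVW, 6.12], the complex $G(\cO_\xi)$ is acyclic provided that every
morphism $Z\to Y$, with $Z$ finite over $\cO_\xi$, lifts to $V$. Such a $Z$
is a disjoint union of henselian local schemes, with residue fields
$\kappa'$ finite over $\kappa_\xi$. The point $\Spec\kappa'\to Y$ lifts to
$V$ over the completion of $\kappa'$. Since $\kappa'$ is algebraically
closed in its completion and $V\to Y$ is \'etale, the lift is defined over
$\kappa'$. It extends to $Z$ by Hensel's lemma.

For a complex of presheaves $P$ put $P'(X)=\RG(X^\an,P^\an)$, and let
$\Sing P$ be the homotopy colimit of $P(\Delta^\bullet)$, where
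$\Delta^\bullet$ is the algebraic cosimplicial simplex. Let $N=C_*G$ be the
Suslin complex. Its sheafification is $C(V/Y)$. Consider the square
$$
\begin{CD}
\Sing G @>>> \Sing N\\
@VVV @VVV\\
\Sing G' @>>> \Sing N'.
\end{CD}
$$
The upper map is a quasi-isomorphism, and $\Sing N\simeq N(k)$. By Corollary
1 we have $\Sing N'\simeq N'(k)=N(k)$, so the right map is a
quasi-isomorphism too. But $G'=0$. Hence $N(k)=0$, which proves Claim 1.

\head{Claim 2} {\it If $F\in HI$ is negligible, there is a negligible
$F_1\in DM^{\leq0}$ with $(F\otimes M)(L)\simeq(F_1\otimes M)(L)[1]$ for all
$M$ and all complete extensions $L$.}

\medskip
Let $\alpha\in F(Y)$. By Theorem 0, $\alpha$ dies on a chart over each
$\xi\in Y^\an$. The disjoint union $V$ of these charts is a covering, and
$\alpha:M(Y)\to F$ factors through $C(V/Y)$. Summing over all $(Y,\alpha)$
gives a map $C\to F$ which is surjective on $\cH^0$. Its fibre $F_1$ lies in
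$DM^{\leq0}$ and has the required properties by Claim 1.

\medskip
To prove the theorem we may assume $M=M(X)$. We may also assume
$Q\in DM^{\leq0}$, since $Q$ is the colimit of its truncations. We show by
induction on $r$, for all such $Q$ at once, that $H^i((Q\otimes M)(L))=0$
for $i>-r$. For $r=0$ this is right $t$-exactness. For the induction step
use the triangle $\tau_{\leq-1}Q\to Q\to\cH^0(Q)$. The induction hypothesis
applies to $(\tau_{\leq-1}Q)[-1]$, and to the object $F_1$ attached to
$\cH^0(Q)$ by Claim 2. In both cases we gain one degree. $\square$

\sect{3. GAGA for projective spaces}

The comparison map for $\IP^r$ becomes an isomorphism after $r$ Tate twists.

\head{Theorem 3} {\it Let $M\in DM$ and $N=M(r)$. For a projective bundle
$p:Y\to S$ of relative dimension $r$ over a smooth variety, the natural map
$$
(Rp_*N)^\an\longrightarrow Rp^\an_*N^\an
$$
is a quasi-isomorphism. In particular
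$\RG(\IP^r,N)\isom\RG(\IP^{r,\an},N^\an)$.}

\medskip
By Theorem 0, applied to $\uHom(M(\IP^r),N)$, and by Remark 0 (i), the map
on stalks at $\xi\in S^\an$ is the comparison map for $\IP^r$ over $H_\xi$.
So for given $r$ the last assertion, for all $k$, implies the first. We
prove it in the steps (3.1) to (3.4). In the first three we take $N=M(1)$.
For $R>1$ put
$$
A_R=\{1/R\leq|t|\leq R\}\subset\Gm^\an .
$$

\head{(3.1)} We first compare $\Gm$ with the charts over large annuli.

\head{Lemma 5} {\it Let $Z_R$ be the cone of $\RG(\Gm,N)\to N\{A_R\}$. For
every $R>1$ there is $R'>R$ such that $Z_{R'}\to Z_R$ is zero on
cohomology.}

\head{Proof} For a smooth curve $V$ put $T(V)=\uHom(M(V),\Lambda(1))$. Let
$Q_R\in DM$ be the cone of $T(\Gm)\to\colim T(V)$, where $V$ runs through
the charts over $A_R$. By (B) we have $Z_R=(Q_R\otimes M)(k)$. The
cohomology of $\Lambda(1)$ on a smooth scheme $Y$ consists of
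$$
H^0_\et(Y,\mu_n),\qquad H^1_\et(Y,\mu_n),\qquad
\Pic(Y)/n\subset H^2_\et(Y,\mu_n),
$$
in the degrees $0,1,2$. So $Q_R$ has cohomology sheaves only in the degrees
$-1,\dots,2$. Put $R'=2R/\eps$. We will show:
\begin{itemize}
\item[$(*)$] $Q_{R'}(L)\to Q_R(L)$ is zero on cohomology for every complete
extension $L$.
\end{itemize}
Granting this, the image of $\cH^i(Q_{R'})\to\cH^i(Q_R)$ is negligible. By
Theorem 2 the map $(\cH^i(Q_{R'})\otimes M)(k)\to(\cH^i(Q_R)\otimes M)(k)$
is then zero. So a composite of four such transition maps is zero on the
cohomology of $Z_R$, and the lemma follows.

We may restrict to connected charts $V$. They are affine curves with a
rational point over $t=1$, hence geometrically connected. Therefore the cone
of
$$
\RG_\et(\mathbb G_{m,\bar k},\mu_n)\longrightarrow\colim\RG_\et(V_{\bar k},\mu_n)
$$
is a Galois module $E_R$ placed in degree $1$. It is the quotient of
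$\colim H^1_\et(V_{\bar k},\mu_n)$ by the subgroup $\Lambda\cdot(t)$.

The map $E_{R'}\to E_R$ is zero. Indeed, let $W$ be a $\mu_n$-torsor on
$V_{\bar k}$, for a chart $V$ over $A_{R'}$. Over the completion of
$\bar k$, its pull-back to $A_{R'}$ is the Kummer torsor of a unit
$c\,t^a(1+h)$, where $h$ is a Laurent series without constant term and
$|h|<1$ on $A_{R'}$. On $A_{3R/2}$ we have $|h|<\eps$. So after subtracting
$a\cdot(t)$ we may assume that $W$ has an analytic section there. The torsor
and this section are defined over a finite extension $k'/k$. The Weil
restriction of $W$ along $V_{k'}\to V$ is then a chart over $A_R$ on which
the class of $W$ dies.

By the Hochschild--Serre spectral sequence and the invariance of geometric
\'etale cohomology under field extension, we obtain the following for all
$i$ and $L$. If $V$ is a chart over $A_{R'}$, then every class in
$H^i_\et(V_L,\mu_n)$ comes from $H^i_\et(\mathbb G_{m,L},\mu_n)$ after
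passing to a suitable chart over $A_R$. For $i\leq1$ the group
$H^i_\et(\mathbb G_{m,L},\mu_n)$ moreover injects into the colimit over the
charts, as one sees by evaluating at $t=1$ and noting that $t^a$ is an
$n$-th power on an annulus only if $n\mid a$. Since
$\Pic(\mathbb G_{m,L})=0$, it remains for $(*)$ to show that a class
$z\in\Pic(V_L)/n$ dies on a chart over $A_R$.

On such a chart the \'etale class of $z$ becomes
$\beta_0+\chi\cup(t)$, with $\beta_0\in H^2(L,\mu_n)$ and
$\chi\in H^1(L,\Lambda)$. It vanishes at every point with values in a field.
The point $t=1$ gives $\beta_0=0$. Let $H$ be the completion of $L(t)$ for
the Gauss norm of radius $1$, and let $L_1/L$ be the cyclic extension
defined by $\chi$, of degree $e$. Since $\chi\cup(t)$ vanishes over $H$, the
element $t$ is the norm of some $f\in L_1H$, and $|f|=1$. The reductions of
the $e$ conjugates of $f$ are rational functions of $t$ with the same order
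at $t=0$. Hence $e=1$ and $\chi=0$. This proves $(*)$. $\square$

\head{(3.2)} Now we pass from charts to sections of the analytic sheaf. Let
$\eta_\rho$ be the Gauss point of the disc $\{|t|\leq\rho\}$.

\head{Lemma 6} {\it Let $F=\cH^i(N)$, so that $F(\Gm)=H^i(\Gm,N)$.
\begin{itemize}
\item[(a)] $F(\Gm)\to F(H_{\eta_\rho})$ is injective for every $\rho>0$.
\item[(b)] If $R'>R/\eps$, then the restriction to $A_R$ of any section of
$F^\an$ over $A_{R'}$ comes from $F(\Gm)$.
\end{itemize}}

\head{Proof} Every neighbourhood of $\eta_\rho$ contains a thin annulus
$A=\{r\leq|t|\leq r'\}$, with $\rho<r<r'$ as close to $\rho$ as we wish. Let
$R_1>1$ be arbitrary. For all large $m$ there is $c\in k^\times$ with
$r^mR_1<|c|<r'^{\,m}/R_1$. The finite \'etale map
$$
\psi:\Gm\longrightarrow\Gm,\qquad\psi(t)=t^m/c,
$$
then satisfies $\psi^{-1}(A_{R_1})\subset A$. If $V$ is a chart over $A$,
its Weil restriction $W$ along $\psi$ is a chart over $A_{R_1}$. Pull-back
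along $\psi^*W\to V$, followed by transfer along $\psi^*W\to W$, defines a
map $\psi_*:N\{A\}\to N\{A_{R_1}\}$. It is compatible with the transfers on
$\RG(\Gm,N)$ and on $F^\an$. We shall use the function
$$
g_x=\frac{\psi(t)-x}{\psi(t)-1}\cdot\frac{t-1}{t-x},\qquad
\dv g_x=\psi^*(x)-\psi^*(1)-(x)+(1).
$$

(a) Suppose $\alpha\in F(\Gm)$ dies at $\eta_\rho$. By Theorem 0 it dies in
$H^i(N\{A\})$ for some $A$ as above, so $\psi_*\alpha$ dies in
$H^i(N\{A_{R_1}\})$. For large $R_1$, Lemma 5 gives $\psi_*\alpha=0$. Since
$g_x(0)=g_x(\infty)=1$, fact (D) over the field $k(x)$ shows that
$\psi_*\alpha-\alpha$ is constant. So $\alpha$ is constant, and
$m\alpha=\psi_*\alpha=0$ for all large $m$. Hence $\alpha=0$.

(b) Let $\alpha\in F^\an(A_{R'})$. Take $\rho=1$, and choose
$A\subset A_{R'}$ such that $\alpha$ comes from a chart $V$ over $A$. As $V$
is a curve, $H^i(V,N)\to F(V)$ is surjective. So $\beta=\psi_*\alpha$ comes
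from $H^i(N\{A_{R_1}\})$. By Lemma 5, if $R_1\geq R'$ is large enough, the
restriction of $\beta$ to $A_R$ comes from $F(\Gm)$.

Let $x$ be a point of $A_R$ with values in a complete extension. For
$|t|\geq R'$ we have $|\psi(t)|>R_1$, and both factors of $g_x$ are
$\approx1$. For $|t|\leq1/R'$ we have $|\psi(t)|<1/R_1$, and the two factors
are $\approx x$ and $\approx x^{-1}$. So $\supp g_x$ lies over
$\{1/R'<|t|<R'\}$, and Theorem 1 (a) gives
$\beta(x)-\beta(1)=\alpha(x)-\alpha(1)$. Thus $\alpha-\beta$ is constant on
$A_R$. $\square$

\head{(3.3)} Cover $\IP^{1,\an}$ by the closed sets $\{|t|\leq R\}$ and
$\{|t|\geq1/R\}$, with intersection $A_R$. The Mayer--Vietoris sequence of
the standard affine covering of $\IP^1$ maps to that of this closed
covering. Regard the latter as a sequence of pro-groups for $R\to\infty$. By
Corollary 1 and Theorem 1 (b), the maps for the two discs are isomorphisms
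of pro-groups. By Corollary 1 and Lemma 6, so is the map for the annulus.
The five lemma proves Theorem 3 for $r=1$.

\head{(3.4)} Let $r\geq2$ and $N=M(r)$, and argue by induction. Let
$B\to\IP^r$ be the blow-up of a rational point $x$, with exceptional divisor
$E\cong\IP^{r-1}$. There is a $\IP^1$-bundle $p:B\to\IP^{r-1}$, and
$Rp_*N=M(r)\oplus M(r-1)[-2]$. By the cases $1$ and $r-1$ of the theorem,
the comparison map is an isomorphism for $B$. It is also an isomorphism for
$E$ and for $x$.

The blow-up square induces a homotopy cartesian square on $\RG(-,N)$, by
(A). It does so on $\RG(-^\an,N^\an)$ as well. This follows from topological
proper base change and Remark 0 (i), because $B\to\IP^r$ is proper and is an
isomorphism away from $x$. Hence the comparison map is an isomorphism for
$\IP^r$, and Theorem 3 is proved. $\square$

\sect{4. GAGA for zero-cycles}

\head{Theorem 4} {\it Let $X$ be a smooth projective $k$-variety of pure
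dimension $d$, let $M\in DM$, and let $N=M(d)$. Then}
$$
\RG(X,N)\isom\RG(X^\an,N^\an).
$$

\head{Proof} For a complex $E$ of Nisnevich sheaves on a smooth variety $S$,
let $\Delta(S,E)$ be the cone of the comparison map. A morphism $f:Y\to S$
and a complex $E$ on $Y$ give a map
$$
b_f:\Delta(S,Rf_*E)\longrightarrow\Delta(Y,E),
$$
natural in $E$ and compatible with composition. By Remark 0 (iii) it is an
isomorphism if $f$ is a closed immersion.

Choose an embedding $i:X\to\IP=\IP^r$. Let $\gamma:X\to X\times\IP$ be its
graph, with image $\Gamma$, and let $p$ and $q$ be the projections to $X$
and $\IP$. Put $N_1=N(r)[2r]$. The cycle class
$[\Gamma]\in H^{2r}_\Gamma(X\times\IP,\Lambda(r))$ is a morphism
$\gamma_*\Lambda\to\Lambda(r)[2r]$. It gives a morphism of complexes on
$(X\times\IP)_\Nis$,
$$
u:\ \gamma_*N=\gamma_*\Lambda\otimes p^{-1}N\longrightarrow
\Lambda(r)[2r]\otimes N\longrightarrow N_1 .
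$$
For $(f,S)=(p,X)$ and for $(f,S)=(q,\IP)$ we have a commutative square
$$
\begin{CD}
\Delta(S,Rf_*\gamma_*N) @>{Rf_*u}>> \Delta(S,Rf_*N_1)\\
@V{b_f}VV @VV{b_f}V\\
\Delta(X\times\IP,\gamma_*N) @>{u}>> \Delta(X\times\IP,N_1).
\end{CD}
$$
In both cases the left map is an isomorphism, because $\gamma$ and
$f\gamma$ are closed immersions. Both terms on the left are isomorphic to
$\Delta(X,N)$.

Take $f=q$. Then $Rq_*N_1$ is the restriction to $\IP$ of the motive
$$
\uHom(M(X),M(d+r))[2r]\cong\bigl(M\otimes\uHom(M(X),\Lambda(d))\bigr)(r)[2r],
$$
where we have used (B). By Theorem 3 the upper right corner vanishes. So the
lower map is zero.

Take $f=p$. Then the right map is an isomorphism by Theorem 3. Let $h$ be
the hyperplane class of $\IP$. By the projective bundle formula,
$$
Rp_*N_1=\bigoplus_{a=0}^rN(a)[2a]\cdot h^{r-a}.
$$
The map $Rp_*u:N\to Rp_*N_1$ is multiplication by
$[\Gamma]=\sum_a(i^*h)^ah^{r-a}$. Its component for $a=0$ is the identity.
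So the upper map, and with it the lower map, is split injective.

A split injection which is zero has zero source. Hence $\Delta(X,N)=0$.
$\square$

\medskip
The natural map $(R\lambda_*\mu_n^{\otimes j})^\an\to R\pi_*\mu_n^{\otimes j}$
is a quasi-isomorphism, because both sides have the stalk
$\RG_\et(H_\xi,\mu_n^{\otimes j})$ at $\xi$, by Theorem 0 and
[Be2, 4.2.4]. With (E) we obtain:

\head{Corollary 2} {\it For $j\geq d$ and all $i$,
$$
H^i(X,\IZ/n(j))\isom H^i(X^\an,\tau_{\leq j}R\pi_*\mu_n^{\otimes j}).
$$
In particular,}
$$
CH_0(X)/n\cong H^d(X^\an,R^d\pi_*\mu_n^{\otimes d}),\qquad
SK_1(X)/n\cong H^d(X^\an,R^{d+1}\pi_*\mu_n^{\otimes(d+1)}).
$$

\head{Proof} Apply Theorem 4 to $M=\Lambda(j-d)$. For the last two formulas
take $i=d+j$ with $j=d$ and $j=d+1$, and use that $X^\an$ has cohomological
dimension at most $d$. $\square$

\head{Remark 1} For $d\geq1$ and $n>1$ the comparison fails in weight $d-1$.
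Let $E$ be a Tate curve over $k$ and $X=E\times\IP^{d-1}$. By Theorem 3 and
the projective bundle formula, the comparison map for $\Lambda(d-1)$ on $X$
has that for the constant sheaf $\Lambda$ on $E$ as a direct summand, up to
shift. But $H^1(E_\Nis,\Lambda)=0$, whereas $E^\an$ is homotopy equivalent
to a circle.

\sect{5. Application to the Hasse principle and to class field theory}

Let $K$ be a finitely generated extension of $k$ of transcendence degree
$d$. We let $v$ run through the absolute values of $K$ which extend that of
$k$, and write $K_v$ for the completion. A Galois cohomology class of $K$ is
called {\it locally trivial} if it dies in every $K_v$.

\head{Theorem 5} {\it For all $n\geq1$ and $j\geq d$ the map
$$
H^{j+1}(K,\mu_n^{\otimes j})\longrightarrow
\prod_vH^{j+1}(K_v,\mu_n^{\otimes j})
$$
is injective. If $X$ is a smooth projective model of $K$, then}
$$
H^{j+1}_{nr}(K/k,\mu_n^{\otimes j})\isom
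H^0(X^\an,R^{j+1}\pi_*\mu_n^{\otimes j}).
$$

\medskip
We first exhibit the relevant motive. Choose $e\geq1$ with
$\mu_n^{\otimes e}\cong\Lambda$. By (E), a generator of $\mu_n^{\otimes e}$
is a morphism $\Lambda\to\Lambda(e)$. Let $M_0$ be the cone of
$\Lambda\to\colim_m\Lambda(me)$. Again by (E), the colimit of the
$\Lambda(j+me)$ is $R\lambda_*\mu_n^{\otimes j}$. Hence
$$
M_0(j)\simeq\tau_{>j}R\lambda_*\mu_n^{\otimes j}.\leqno(5.1)
$$
So Lemma 6 applies to this complex for $j\geq1$, and Theorem 4 applies for
$j\geq d$. Its lowest cohomology sheaf is
$F=R^{j+1}\lambda_*\mu_n^{\otimes j}$. For a smooth projective model $X$,
the group $F(X)$ consists of the classes in $H^{j+1}(K,\mu_n^{\otimes j})$
which have no residue along any divisor of $X$ [BO]. This is the unramified
cohomology.

\head{Lemma 7} {\it Let $j\geq1$, let $Y$ be a smooth irreducible variety,
let $D\subset Y$ be a prime divisor, and let
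$\alpha\in H^{j+1}(k(Y),\mu_n^{\otimes j})$ be locally trivial. Then its
residue $\beta\in H^j(k(D),\mu_n^{\otimes(j-1)})$ is locally trivial. If
$\beta=0$, then the restriction of $\alpha$ to $k(D)$ is locally trivial.}

\head{Proof} Put $\kappa=k(D)$. As a $k$-algebra, the henselization of $Y$
at the generic point of $D$ is isomorphic to that of $\IA^1_\kappa$ at $0$.
Hence there is an \'etale neighbourhood $W$ of $0\in\IA^1_\kappa$, with
$k(Y)\subset\kappa(W)$, such that over $\kappa(W)$
$$
\alpha=\alpha_0+(t)\cup\beta,\qquad
\alpha_0\in H^{j+1}(\kappa,\mu_n^{\otimes j}).
$$
If $\beta=0$, then $\alpha_0$ is the restriction of $\alpha$.

Let $L$ be the completion of $\kappa$ at an absolute value extending that of
$k$. For small $\rho$ the Gauss point $\eta_\rho$ of $\IA^{1,\an}_L$ lifts
to $W_L$ with the same completed residue field. This embeds $k(Y)$ into the
complete extension $H_{\eta_\rho}$ of $k$, so $\alpha$ dies there. By Lemma
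6 (a) over $L$, the class $\alpha_0+(t)\cup\beta$ vanishes in
$F(\mathbb G_{m,L})$. Its value at $1$ and its residue at $0$ show that
$\alpha_0$ and $\beta$ die over $L$. $\square$

\head{Proof of Theorem 5} The second assertion is Theorem 4 for the complex
(5.1) in degree $j+1$. We prove the first by induction on $d$. For $d=0$ the
field $K$ is complete, and there is nothing to show. Let $d\geq1$, let $X$
be a smooth projective model, which exists by Hironaka's theorem, and let
$\alpha$ be locally trivial.

By Lemma 7 the residues of $\alpha$ along the divisors of $X$ are locally
trivial. They vanish by the induction hypothesis, since $j-1\geq d-1$. Thus
$\alpha\in F(X)$.

Let $x\in X$ be any point. In a neighbourhood of $x$ choose smooth
irreducible subvarieties $X=Y_0\supset Y_1\supset\dots\supset Y_c$, each a
divisor in the preceding one, such that $x$ is the generic point of $Y_c$.
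Applying Lemma 7 repeatedly, we find that the restriction of $\alpha$ to
$k(x)$ is locally trivial. So $\alpha$ dies in $F(H_\xi)$ for every
$\xi\in X^\an$. By Theorem 0 its image in $H^0(X^\an,F^\an)$ is zero, and
the second assertion gives $\alpha=0$. $\square$

\head{Remark 2} For $d\geq1$ and $n>1$ the Hasse principle fails for
$j=d-1$. Let $E=\Gm^\an/q^\IZ$ be a Tate curve. The covering
$\Gm^\an/q^{n\IZ}\to E$ defines a non-zero class
$\chi\in H^1(k(E),\Lambda)$. It is locally trivial, because the covering is
a local isomorphism of analytic spaces. Over $K=k(E)(t_1,\dots,t_{d-1})$ the
class $\chi\cup(t_1)\cup\dots\cup(t_{d-1})$ is then locally trivial, and it
is non-zero since its iterated residue is $\pm\chi$.

\head{Corollary 3} {\it (a) A quadratic form over $K$ whose Witt class lies
in $I^{d+1}(K)$ is hyperbolic if it is hyperbolic over all $K_v$.

(b) Let $d\leq2$, and let $A$ be a central simple $K$-algebra of squarefree
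degree. An element of $K^\times$ is a reduced norm from $A$ if it is one
over all $K_v$.}

\head{Proof} (a) By [OVV] we have $I^m/I^{m+1}\cong H^m(K,\IZ/2)$. So
Theorem 5 shows successively that the form lies in $I^m(K)$ for all $m$. It
is hyperbolic by the Arason--Pfister theorem.

(b) Let $n$ be the degree of $A$. By [MS, 12.2], an element $a$ is a reduced
norm if and only if $(a)\cup[A]=0$ in $H^3(K,\mu_n^{\otimes2})$, and
likewise over $K_v$. Apply Theorem 5 with $j=2$. $\square$

\medskip
Finally, let $k$ be a finite extension of $\mathbb Q_p$, and let $X$ be
smooth and projective of pure dimension $d$. The Kato homology groups
$H^K_a(X,\IZ/n)$ for $a=2$ and $a=1$ control the kernel and the cokernel of
the reciprocity map $SK_1(X)/n\to\pi_1^{ab}(X)/n$, see [JS, (4.1)]. They can
now be computed on $X^\an$, whatever the reduction of $X$ is, and also if
$p$ divides $n$.

\head{Corollary 4} {\it For all $a$ and $n$,}
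$$
H^K_a(X,\IZ/n)\cong H^{d-a}(X^\an,R^{d+2}\pi_*\mu_n^{\otimes(d+1)}).
$$

\head{Proof} Extensions of $k$ of transcendence degree at most $d$ have
cohomological dimension at most $d+2$. So for $j=d+1$ the complex (5.1) on
$X$ consists of the single sheaf $R^{d+2}\lambda_*\mu_n^{\otimes(d+1)}$. By
[BO], the Kato complex computes the cohomology of this sheaf. Now apply
Theorem 4. $\square$

\end{document}
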